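\documentclass[11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{rem*}{Remark}

\begin{document}

\title{Ideal points, skein modules at roots of unity, and the\\ Slope Conjecture for Montesinos knots with three tangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Slope Conjecture predicts that the growth rates of the degrees of the colored Jones polynomials of a knot are boundary slopes. We prove it for all Montesinos knots with at most three tangles, and for all knots having a tunnel system whose meridians bound no essential surface. For an arbitrary knot we prove the weaker statement that the required surface exists after drilling out a tunnel system. Our tool is a skein-theoretic form of the finite generation criterion of Chesebro used by Casella, Katerba and Tillmann. As a corollary, the non-Haken surgeries on the first two classes of knots have finitely generated skein modules over $\QQ[A^{\pm1}]$, as conjectured by Detcherry, Kalfagianni and Sikora.
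\end{abstract}

\section{Introduction}

By an \emph{essential surface} in a compact orientable 3--manifold we mean a non-empty, orientable, properly embedded surface whose components are $\pi_1$--injective and are neither spheres nor boundary parallel. Let $K$ be a knot in $S^3$ with exterior $E$. A \emph{boundary slope} of $K$ is the slope of a boundary curve of an essential surface in $E$. A \emph{tunnel system} for $K$ is a non-empty finite set of disjoint properly embedded arcs in $E$, the \emph{tunnels}, whose exterior $H\subset E$ is a handlebody. Every knot has one.

Write $J_{K,n}(t)$ for the $n$th colored Jones polynomial, with $J_{K,2}$ the Jones polynomial, and let $d_+(n)$ and $d_-(n)$ be its highest and lowest degrees. The \emph{Jones slopes} of $K$ are the cluster points of the sequences $4d_\pm(n)/n^2$. Garoufalidis~\cite{G1} conjectured that every Jones slope is a boundary slope. This \emph{Slope Conjecture} is known for alternating and torus knots~\cite{G1}, adequate knots~\cite{FKP}, iterated cables of adequate knots~\cite{KT}, graph knots~\cite{MT} and 2--fusion knots~\cite{GV}. For Montesinos knots it has been proved under conditions on the tangles by Lee and van der Veen~\cite{LV}, by Leng, Yang and Liu~\cite{LYL}, and by Garoufalidis, Lee and van der Veen~\cite{GLV}. Those proofs compute the degrees and then match them with surfaces from the algorithm of Hatcher and Oertel~\cite{HO}. To our knowledge the conjecture has remained open for general Montesinos knots with three tangles.

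Our approach computes no degrees. Chesebro~\cite{C} showed that the trace ring of a component of the character variety of $E$ is a finitely generated module over the polynomial ring in the trace of a slope $\gamma$ exactly when that component detects neither $\gamma$ nor a closed essential surface. Casella, Katerba and Tillmann~\cite{CKT} applied this to whole character varieties, and carried the conclusion to Dehn fillings in order to exclude algebraic non-integral representations. We show that finite generation of this kind lifts from the trace ring to its quantization, the Kauffman bracket skein module. This gives:

\begin{thm}\label{thm:main}
Let $K\subset S^3$ be a knot of one of the following types:
\begin{enumerate}
\item a Montesinos knot with at most three rational tangles;
\item a knot with a tunnel system whose exterior contains no essential surface bounded by meridians of the tunnels.
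\end{enumerate}
Then every Jones slope of $K$ is a boundary slope of $K$.
\end{thm}

In particular the conjecture holds for every pretzel knot $P(a,b,c)$. With no hypothesis on the knot, the method yields the following.

\begin{thm}\label{thm:all}
Let $\gamma$ be a Jones slope of a knot $K\subset S^3$, and let $H$ be the exterior of any tunnel system for $K$. Then $H$ contains an essential surface whose boundary consists of meridians of the tunnels and curves of slope $\gamma$ on $\partial E$, with at least one curve of the latter kind.
\end{thm}

Capping off the meridians gives a surface in $E$ with boundary slope $\gamma$. We do not know how to make it essential in general, so Theorem~\ref{thm:all} falls short of the full Slope Conjecture.

The proofs have two steps. At a root of unity, the Chebyshev homomorphism of Bonahon and Wong~\cite{BW} turns an integral dependence among traces into a relation in the skein module. A finiteness property of leading coefficients then lifts these relations away from roots of unity. The second step needs integral dependence over $\ZZ$, so non-integral representations have to be excluded along with ideal points.

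The same criterion bears on a second problem. Skein modules of closed 3--manifolds are finite dimensional over $\QQ(A)$~\cite{GJS}, and there is a version of this for manifolds with boundary~\cite{BD}. Detcherry, Kalfagianni and Sikora~\cite{DKS} conjectured that the skein module of a closed irreducible non-Haken 3--manifold is already finitely generated over $\QQ[A^{\pm1}]$; see~\cite{Ka} for a recent account. They proved this for surgeries on the figure-eight knot and the $(2,2n+1)$--torus knots~\cite{DKS}, and for Seifert manifolds~\cite{DKS2}. For knot exteriors, the closest result is L\^e's theorem~\cite{Le06} that the skein module of a two-bridge knot is free of finite rank over the polynomial ring in the meridian.

\begin{cor}\label{cor:dks}
If a Dehn surgery on a knot as in Theorem~\ref{thm:main} is irreducible and contains no essential surface, then its skein module is finitely generated over $\QQ[A^{\pm1}]$.
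\end{cor}

Section~\ref{sec:skein} collects the skein theory we need and proves the finiteness property of leading coefficients. Section~\ref{sec:cs} recalls the necessary Culler--Shalen theory and derives the integral dependence. Section~\ref{sec:main} combines the two into a finite generation criterion, Theorem~\ref{thm:criterion}, from which the results above follow.

\section{Skein modules}\label{sec:skein}

Put $R=\ZZ[A^{\pm1}]$. The \emph{skein module} $\Sk(Y)$ of an oriented 3--manifold $Y$ is spanned over $R$ by the isotopy classes of framed links in $Y$, including the empty link $\emptyset$, subject to
\[ L_\times=AL_0+A^{-1}L_\infty \qquad\text{and}\qquad L\sqcup\bigcirc=-(A^2+A^{-2})L. \]
For an oriented surface $F$, stacking makes $\Sk(F)=\Sk(F\times[0,1])$ an algebra, which acts on $\Sk(Y)$ whenever $F\subseteq\partial Y$. We use the following facts from~\cite{Prz}. The algebra $\Sk(F)$ is a free $R$--module on the multicurves without contractible components. Hence the skein module of a handlebody is free over $R$, and it is generated by $\emptyset$ over the algebra of the boundary. Attaching 2--handles and 3--handles induces a surjection on skein modules.

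A module $W$ over an $R$--algebra is \emph{almost finitely generated} if it has a finitely generated submodule $W'$ with $W'_\fm=W_\fm$ for all but finitely many maximal ideals $\fm$ of $R$. This property passes to quotients. Every maximal ideal of $R$ has finite residue field, so such a module becomes finitely generated after inverting one positive integer.

From now on $Y$ is compact and connected, and $\Sigma=\partial Y$ is connected of positive genus. Fix finite families $C\subseteq D$ of disjoint non-contractible simple closed curves on $\Sigma$, with $D$ non-empty.

Remove one point from each curve of $D$ to obtain a punctured surface $\Sigma^\circ$. The curves of $D$ become ideal arcs, and we extend them to an ideal triangulation of $\Sigma^\circ$ with edge set $\mathcal E$. There are no self-folded triangles, since every puncture has valence at least two. Intersection numbers with the edges identify the basis multicurves of $\cA=\Sk(\Sigma^\circ)$ with a finitely generated submonoid $\Lambda\subset\NN^{\mathcal E}$. Let $b_\bn$ be the multicurve with coordinates $\bn$.

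\begin{pro}[\cite{AF}, see also \cite{FKL}]\label{pro:lead}
The product $b_\bm b_\bn$ is a linear combination of multicurves $b_\bu$ with $\bu\le\bm+\bn$ in every coordinate, and the coefficient of $b_{\bm+\bn}$ is a power of $A$.
\end{pro}

Let $|\bn|_C$, $|\bn|_D$ and $|\bn|$ be the sums of the coordinates of $\bn$ over the edges in $C$, in $D$ and in $\mathcal E$. Order $\Lambda$ lexicographically by the triple $(|\bn|_C,|\bn|_D,|\bn|)$, and break ties lexicographically by the coordinates. This is a well-order which respects addition and refines the coordinatewise order.

Let $\Lambda_C$ and $\Lambda_D$ be the submonoids defined by $|\bn|_C=0$ and by $|\bn|_D=0$. They are finitely generated. The corresponding multicurves span subalgebras $\cA_D\subseteq\cA_C\subseteq\cA$. These three algebras have the same images in $\Sk(\Sigma)$ as $\Sk(\Sigma\setminus D)$, $\Sk(\Sigma\setminus C)$ and $\Sk(\Sigma)$, respectively.

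Now let $W$ be an $\cA$--module with generators $v_1,\dots,v_s$. Well-order the pairs $\omega=(\bn,i)$ first by $\bn$ and then by $i$, and put $w_\omega=b_\bn v_i$. Let $W_{\le\omega}$ and $W_{<\omega}$ be the $R$--spans of the $w_{\omega'}$ with $\omega'\le\omega$ and with $\omega'<\omega$. The quotient is cyclic, so
\[ W_{\le\omega}/W_{<\omega}\cong R/\fa_\omega \]
for an ideal $\fa_\omega$. The next statement is a form of generic flatness. Its first part uses the leading term method by which skein algebras are shown to be Noetherian~\cite{PS19}.

\begin{pro}\label{pro:flat}
\begin{enumerate}
\item Only finitely many different ideals occur among the $\fa_\omega$.
\item All but finitely many maximal ideals $\fm$ of $R$ contain a cyclotomic polynomial $\Phi$ such that
\[ \Phi W_\fm\cap(W_{\le\omega})_\fm=\Phi\,(W_{\le\omega})_\fm\quad\text{for all }\omega. \]
\end{enumerate}
\end{pro}

\begin{proof}
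By Proposition~\ref{pro:lead}, multiplication by $b_\bm$ maps $W_{<(\bn,i)}$ into $W_{<(\bm+\bn,i)}$. Modulo the latter, it maps $w_{(\bn,i)}$ to a unit times $w_{(\bm+\bn,i)}$. Hence $\fa_{(\bn,i)}\subseteq\fa_{(\bm+\bn,i)}$. If infinitely many ideals occurred, we could find an index $i$ and a sequence $\bn_1,\bn_2,\dots$ with the $\fa_{(\bn_j,i)}$ pairwise distinct. Since $\Lambda$ is finitely generated, Dickson's lemma gives a subsequence with $\bn_{j+1}\in\bn_j+\Lambda$. This is a strictly ascending chain of ideals in the Noetherian ring $R$, which proves (1).

By (1), the modules $R/\fa_\omega$ have only finitely many associated primes altogether. Let $\fm$ be a maximal ideal not among them. Let $\ell$ be the characteristic of $R/\fm$ and $d$ the order of $A$ in this field. Then $\fm$ contains the cyclotomic polynomials $\Phi_{d\ell^a}$ for all $a\ge0$. A non-maximal prime of $R$ is principal, so it contains at most one of them. We may therefore choose $\Phi=\Phi_{d\ell^a}$ to be a non-zero-divisor on every $(R/\fa_\omega)_\fm$.

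Suppose $0\ne w\in W_\fm$ and $\Phi w\in(W_{\le\omega})_\fm$. Take $\omega'$ least with $w\in(W_{\le\omega'})_\fm$. The class of $w$ in $(R/\fa_{\omega'})_\fm$ is non-zero, and so is the class of $\Phi w$. Thus $\omega'\le\omega$, which proves (2).
\end{proof}

For a root of unity $\zeta$ with minimal polynomial $\Phi$, put $\Sk_\zeta(Z)=\Sk(Z)/\Phi\Sk(Z)$, a module over $\ZZ[\zeta]$. Define the Chebyshev polynomials by $T_N(x+x^{-1})=x^N+x^{-N}$. For a framed link $L$, let $T_N(L)$ be the skein obtained by replacing each component by the combination of its parallel copies prescribed by $T_N$.

\begin{thm}[Bonahon--Wong \cite{BW}, L\^e \cite{Le15}]\label{thm:frob}
Let $Z$ be an oriented 3--manifold, let $N$ be the order of $\zeta^4$, and put $\epsilon=\zeta^{N^2}$, so that $\epsilon^4=1$.
\begin{enumerate}
\item The assignment $L\mapsto T_N(L)$ defines a $\ZZ[\epsilon]$--linear map $\Sk_\epsilon(Z)\to\Sk_\zeta(Z)$.
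\item If a knot $L$ is passed once through a link $L'$, then $T_N(L)\cup L'\in\Sk_\zeta(Z)$ is multiplied by $\zeta^{2N}=\pm1$.
\end{enumerate}
\end{thm}

The references work over $\CC$. However, each identity in the theorem takes place in a regular neighborhood of a link and a ball, that is, in a disjoint union of handlebodies. Its skein module is free, so the identity holds over $\ZZ[\zeta]$.

\section{Elements of Culler--Shalen theory}\label{sec:cs}

All trees are simplicial and all actions are without inversions. A group element or a subgroup is \emph{elliptic} if it fixes a vertex. For an action of $\pi_1(Y)$, a connected subset of $Y$ is elliptic if the image of its fundamental group is. We write $\ell(g)$ for translation length, and use these standard facts~\cite{Se,CM}.

\begin{itemize}
\item[(T1)] A group is elliptic if it has a finite generating set whose elements and their pairwise products are elliptic.
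\item[(T2)] A group of elliptic elements fixes a vertex or fixes a unique end.
\item[(T3)] If $g$ and $h$ are elliptic with fixed trees at distance $d>0$, then $\ell(gh)=2d$, and the axis of $gh$ meets each of the two fixed trees in exactly one point.
\item[(T4)] If $F$ is a field with a discrete valuation $\nu$, then $\SL_2(F)$ acts on a tree with $\ell(g)=2\max(0,-\nu(\tr g))$.
\end{itemize}

We say that $D$ \emph{controls} $C$ in $Y$ if the following holds for every action of $\pi_1(Y)$ on a tree: whenever all components of $\Sigma\setminus D$ are elliptic, so are all components of $\Sigma\setminus C$.

\begin{thm}[Culler--Shalen \cite{CS}]\label{thm:cs}
Suppose $Y$ is irreducible and $D$ does not control $C$. Then $Y$ contains an essential surface whose boundary curves are parallel to curves of $D$, with at least one of them parallel to a curve of $D\setminus C$.
\end{thm}

To see this, take an action violating the definition. By \cite[Proposition 2.3.1]{CS} there is an essential surface with elliptic complementary regions whose boundary lies in an annular neighborhood of $D$. It has to meet the annuli around $D\setminus C$, since otherwise every component of $\Sigma\setminus C$ would be elliptic.

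We next prove the counterpart of Chesebro's criterion that we need. It is stated for fourth powers of traces, in order to absorb the roots of unity that appear in Theorem~\ref{thm:frob}.

Replace the punctures of $\Sigma^\circ$ by small holes, take a collar $\Sigma^\circ\times[0,1]$ in $Y$, and attach thin 1--handles to it inside $Y$. In this way we obtain a handlebody $V\subset Y$ for which $\pi_1(V)\to\pi_1(Y)$ is onto. By~\cite{PS00}, $\Sk_{-1}(V)$ is a finitely generated commutative ring under disjoint union. The class of a framed knot depends only on the element $g\in\pi_1(V)$ that it represents; denote this class by $-I_g$. Then
\[ I_1=2,\qquad I_{gh}=I_{hg},\qquad I_gI_h=I_{gh}+I_{g^{-1}h}. \]
By \cite[Lemma 1.9 and Theorem 2.12]{Ch}, any function from a group to an algebraically closed field, of any characteristic, that satisfies these identities is the character of a representation into $\SL_2$.

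Let $\mathcal J\subset\Sk_{-1}(V)$ be the ideal generated by the differences $I_g^4-I_{g'}^4$, where $g$ and $g'$ have the same image in $\pi_1(Y)$. For each component of $\Sigma^\circ\setminus D$ choose a finite generating set of its fundamental group. Represent all these generators and their pairwise products by framed knots $\delta_1,\dots,\delta_m$ in $(\Sigma^\circ\setminus D)\times[0,1]$.

\begin{pro}\label{pro:integral}
Suppose $D$ controls $C$, and let $\beta$ be a simple closed curve in $\Sigma^\circ\setminus C$. There is a polynomial $P\in\ZZ[x,y_1,\dots,y_m]$, monic in $x$, such that
\[ P(I_\beta^4,I_{\delta_1}^4,\dots,I_{\delta_m}^4)\in\mathcal J. \]
\end{pro}

\begin{proof}
It suffices to show that $I_\beta$ is integral over $\ZZ[I_{\delta_1},\dots,I_{\delta_m}]$ in the ring $\Sk_{-1}(V)/\mathcal J$. As this ring is Noetherian, we may check this modulo each minimal prime. Suppose it fails in such a quotient. Let $F$ be the fraction field of the quotient and $B\subset F$ the subring generated by the $I_{\delta_j}$. Then $I_\beta^{-1}$ is not a unit of $B[I_\beta^{-1}]$, so it lies in a maximal ideal. The localization at this ideal is dominated by a discrete valuation ring of $F$ \cite[7.1.7]{EGA}. We obtain a discrete valuation $\nu$ with
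\[ \nu(I_{\delta_j})\ge0\ \text{ for all } j,\qquad \nu(I_\beta)<0. \]
After a finite extension of $F$ and of $\nu$, the function $g\mapsto I_g$ is the character of a representation $\pi_1(V)\to\SL_2(F)$. By (T4), $\pi_1(V)$ acts on a tree. The definition of $\mathcal J$ shows that the kernel $G$ of $\pi_1(V)\to\pi_1(Y)$ consists of elliptic elements.

If $G$ fixes a vertex, then $\pi_1(Y)$ acts on the fixed tree of $G$ with the same translation lengths. Otherwise $G$ fixes a unique end by (T2), and this end is fixed by $\pi_1(V)$ because $G$ is normal. Then $\ell=|\chi|$ for a homomorphism $\chi\colon\pi_1(V)\to\ZZ$ vanishing on $G$, and $\pi_1(Y)$ acts on a line with the same translation lengths.

In both cases $\pi_1(Y)$ acts on a tree with every $\delta_j$ elliptic and $\beta$ not elliptic. By (T1), all components of $\Sigma\setminus D$ are elliptic. This contradicts the assumption that $D$ controls $C$.
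\end{proof}

The valuations in this proof include both sources of surfaces considered in~\cite{CKT}. Those that are trivial on the prime field play the role of ideal points, and the others play the role of algebraic non-integral representations.

\section{Main Results}\label{sec:main}

We first transfer Proposition~\ref{pro:integral} to an arbitrary root of unity. The Chebyshev homomorphism is used in~\cite{DKS} to bound skein modules at roots of unity from below; here it bounds them from above. The rescaling by fourth roots of unity in the proof is in the spirit of March\'e~\cite{Ma}.

\begin{pro}\label{pro:root}
Suppose $D$ controls $C$. Let $\beta$ be a simple closed curve in $\Sigma^\circ\setminus C$ and let $\Phi$ be a cyclotomic polynomial. Then there is an element
\[ \Xi=\beta^e+\sum_{j<e}f_j\beta^j\in\cA,\qquad f_j\in\cA_D, \]
such that $\Xi\cdot\Sk(Y)\subseteq\Phi\,\Sk(Y)$.
\end{pro}

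\begin{proof}
Let $\zeta$ be a root of $\Phi$, and take $N$ and $\epsilon$ as in Theorem~\ref{thm:frob}. Write $L^{(4)}$ for four parallel copies of a framed link $L$. Put $z_j=T_N(\delta_j^{(4)})\in\cA_D$, and with $P$ as in Proposition~\ref{pro:integral} define
\[ \Xi=P\big(T_N(\beta)^4,z_1,\dots,z_m\big), \]
where in each monomial the $z_j$ are written in order and to the left of $\beta$. Since $P$ is monic in $x$ and $T_N$ is monic, $\Xi$ has the required form. Let $L'$ be a framed link in $Y$, which we may take disjoint from $V$. We must show that $\Xi\cdot L'=0$ in $\Sk_\zeta(Y)$.

Embed $V$ in $S^3$, preserving orientation. For a framed link $L\subset V$, let $\#L$ be its number of components and $w(L)$ the sum of the entries of its linking matrix in $S^3$, for some orientation of $L$. Put
\[ k(L)=2\#L-w(L)\in\ZZ/4. \]
This does not depend on the orientation. The Kauffman bracket of $L$ in $S^3$ is a non-zero element of $A^{k(L)}\ZZ[A^{\pm4}]$. Applying this to the terms of the skein relations gives
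\[ k(L_0)=k(L_\times)-1,\qquad k(L_\infty)=k(L_\times)+1,\qquad k(L\sqcup\bigcirc)=k(L)+2. \]
Hence, with $u=-\epsilon^{-1}$, the assignment $L\mapsto u^{k(L)}L$ defines an additive map $\Sk_{-1}(V)\to\Sk_\epsilon(V)$. Combining it with Theorem~\ref{thm:frob}(1) for $Z=Y\setminus L'$, we get an additive map
\[ \psi\colon\Sk_{-1}(V)\to\Sk_\zeta(Y),\qquad \psi(L)=u^{k(L)}\,T_N(L)\cup L'. \]
Adding four parallel copies of a knot to $L$ does not change $k(L)$. In particular $k$ vanishes on every link of the form $L^{(4)}$, so
\[ \Xi\cdot L'=\psi\big(P(I_\beta^4,I_{\delta_1}^4,\dots,I_{\delta_m}^4)\big). \]

It remains to show that $\psi(\mathcal J)=0$. The ideal $\mathcal J$ is additively spanned by the differences $X^{(4)}\cup L-X'^{(4)}\cup L$, where $X$ and $X'$ are framed knots in $V\setminus L$ that are freely homotopic in $Y$. So it is enough to check that
\[ T_N(X^{(4)}\cup L)\cup L'\in\Sk_\zeta(Y) \]
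is unchanged by crossing changes involving $X$ and by changes in the framing of $X$. In $\Sk_\epsilon(Y\setminus L')$, a crossing change multiplies a link by $\epsilon^2=\pm1$, and a unit change of framing multiplies it by $-\epsilon^{\pm3}$. Passing $X$ through $L$ changes four crossings of $X^{(4)}\cup L$, and passing $X$ through itself changes sixteen. A unit change in the framing of $X$ amounts to four changes of framing in the same direction and six crossing changes. In each case the total factor is $1$. Finally, passing $X$ through $L'$ contributes $(\zeta^{2N})^4=1$ by Theorem~\ref{thm:frob}(2).
\end{proof}

The following criterion is our main tool.

\begin{thm}\label{thm:criterion}
Suppose $\Sk(Y)$ is almost finitely generated over $\Sk(\Sigma)$, and $D$ controls $C$. Then every finite subset of $\Sk(Y)$ lies in an $\Sk(\Sigma\setminus C)$--submodule which is almost finitely generated over $\Sk(\Sigma\setminus D)$. If $C$ is empty, then $\Sk(Y)$ itself is almost finitely generated over $\Sk(\Sigma\setminus D)$.
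\end{thm}

\begin{proof}
Enlarge the finite subset to $\{v_1,\dots,v_s\}$ so that $W=\sum_i\cA v_i$ satisfies $W_\fm=\Sk(Y)_\fm$ for all but finitely many $\fm$. Call $\fm$ \emph{good} if this equality and the conclusion of Proposition~\ref{pro:flat}(2) both hold. All but finitely many maximal ideals are good. We show that $\sum_i\cA_Cv_i$ is almost finitely generated over $\cA_D$, which gives both assertions.

The coordinates of a multicurve are the sum of those of its components. So $\Lambda_C$ is generated by the coordinates $\bm_1,\dots,\bm_l$ of finitely many simple closed curves $\beta_1,\dots,\beta_l$ in $\Sigma^\circ\setminus C$.

Fix a good $\fm$ and the corresponding polynomial $\Phi\in\fm$. For each $\beta_j$, let $\Xi_j$ and $e_j$ be given by Proposition~\ref{pro:root}. Let $\omega=(\bn,i)$, where $\bn\in\Lambda_C$ and $|\bn|_D>\sum_je_j|\bm_j|_D$. Then
\[ \bn=e_j\bm_j+\bn'\quad\text{for some } \bn'\in\Lambda_C \text{ and some } j \text{ with } |\bm_j|_D>0. \]
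The lower terms of $\Xi_j$ lie in $\cA_C$ and involve only multicurves $b_\bu$ with $|\bu|_D<e_j|\bm_j|_D$. By Proposition~\ref{pro:lead}, the element $\Xi_jb_{\bn'}v_i$ is therefore congruent to a unit times $w_\omega$ modulo $W_{<\omega}$. On the other hand, it lies in
\[ \Phi W_\fm\cap(W_{\le\omega})_\fm=\Phi\,(W_{\le\omega})_\fm. \]
So the generator of $(R/\fa_\omega)_\fm$ is divisible by $\Phi\in\fm$, and this module is zero. In other words, $\fa_\omega\not\subseteq\fm$.

The lower bound on $|\bn|_D$ in this argument depends on $\fm$, but Proposition~\ref{pro:flat}(1) removes the dependence. Since there are only finitely many ideals, there is an integer $k$ with the following property: every ideal $\fa_{(\bn,i)}$ with $\bn\in\Lambda_C$ and $|\bn|_D>k$ also occurs for elements of $\Lambda_C$ with $|\cdot|_D$ arbitrarily large. None of these ideals is contained in a good $\fm$.

Let $W'$ be the $R$--span of the $w_{(\bn,i)}$ with $\bn\in\Lambda_C$ and $|\bn|_D\le k$. Since $\Lambda_C$ is an initial segment of $\Lambda$, induction along the well-order gives
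\[ W'_\fm=\Big(\sum_i\cA_Cv_i\Big)_\fm\quad\text{for every good }\fm. \]
By Proposition~\ref{pro:lead}, $W'$ is an $\cA_D$--module. Each $\bn$ in its definition is the sum of an element of $\Lambda_D$ and at most $k$ of the $\bm_j$. A second induction shows that $W'$ is generated over $\cA_D$ by the finitely many $w_{(\bn,i)}$ in which $\bn$ is a sum of at most $k$ of the $\bm_j$.
\end{proof}

We now return to a knot $K$ with exterior $E$ and meridian $\mu$. The colored Jones function is $q$--holonomic~\cite{GL}, so by~\cite{G2} the degrees $d_\pm(n)$ agree with quadratic quasi-polynomials for large $n$. In particular, the Jones slopes are rational numbers. The next proof is a variant of the Newton polygon argument of~\cite{G2}.

\begin{pro}\label{pro:jones}
Let $\gamma=p/q$ be a slope with $q>0$. If $\Sk(\partial E)\cdot\emptyset$ is contained in an almost finitely generated $R[\gamma]$--submodule of $\Sk(E)$, then $\gamma$ is not a Jones slope of $K$.
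\end{pro}

\begin{proof}
Let $\lambda$ be the zero-framed core of the solid torus around $K$. Define skeins $e_n$ in this solid torus, for $n\in\ZZ$, by $e_0=0$, $e_1=\emptyset$ and $\lambda e_n=e_{n+1}+e_{n-1}$. For $s\in\Sk(E)$, let $f_s(n)$ be the Kauffman bracket of $s\cup e_n$ in $S^3$. Then
\[ f_\emptyset(n)=(-1)^{n-1}\,\frac{A^{2n}-A^{-2n}}{A^2-A^{-2}}\,J_{K,n}(A^{-4})\qquad(n\ge1). \]
The action of the skein algebra of the torus on the solid torus~\cite{FG} gives, for even $m$,
\begin{align*}
f_{\mu s}(n)&=-(A^{2n}+A^{-2n})f_s(n),\\
f_{T_m(\gamma)s}(n)&=A^{mp(2n+mq)}f_s(n+mq)+A^{-mp(2n-mq)}f_s(n-mq).
\end{align*}
Here the signs are those for which a unit increase of framing multiplies a link by $-A^3$. Put $g_s(n)=A^{pn^2/q}f_s(n)$. The second formula becomes
\[ g_{T_m(\gamma)s}(n)=g_s(n+mq)+g_s(n-mq). \]

Take $m$ to be an even common period of the quasi-polynomials $d_\pm$. Over $\QQ(A)$, the elements $\mu^j\cdot\emptyset$ lie in a finitely generated module over $\QQ(A)[\gamma]$, and hence over the Noetherian subring $\QQ(A)[T_m(\gamma)]$. So for some $d$ there is a relation
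\[ \mu^d\cdot\emptyset=\sum_{j<d}a_j\big(T_m(\gamma)\big)\,\mu^j\cdot\emptyset \]
with $a_j\in\QQ(A)[x]$. Writing $g=g_\emptyset$, we obtain
\begin{equation}\label{eq:rec}
(A^{2n}+A^{-2n})^d\,g(n)=\sum_{j<d}\ \sum_k c_{j,k}\,\big(A^{2(n+kmq)}+A^{-2(n+kmq)}\big)^j\,g(n+kmq).
\end{equation}
The sum is finite, and the $c_{j,k}\in\QQ(A)$ do not depend on $n$.

Suppose $p/q$ is a Jones slope arising from $d_-$. Then for large $n$ in some residue class modulo $m$, the highest $A$--degree of $g(n)$ is $bn+O(1)$ for a constant $b$. All arguments of $g$ in \eqref{eq:rec} lie in that class. The left side has degree $(2d+b)n+O(1)$, and the right side has degree at most $(2d-2+b)n+O(1)$. This is a contradiction. If $p/q$ arises from $d_+$, compare lowest degrees in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $Y=H$, so that $\Sk(Y)$ is generated by $\emptyset$ over $\Sk(\Sigma)$. Let $C$ consist of one meridian for each tunnel. Let $D$ consist of $C$ and a curve of slope $\gamma$ on $\partial E$ that misses the ends of the tunnels. The surface $\Sigma\setminus C$ is $\partial E$ with finitely many discs removed. Under the map $\Sk(H)\to\Sk(E)$, the action of $\Sk(\Sigma\setminus C)$ thus becomes that of $\Sk(\partial E)$, and the action of $\Sk(\Sigma\setminus D)$ becomes that of $R[\gamma]$.

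If $D$ controlled $C$, then Theorem~\ref{thm:criterion} applied to $\{\emptyset\}$ would verify the hypothesis of Proposition~\ref{pro:jones}, and $\gamma$ would not be a Jones slope. So $D$ does not control $C$, and Theorem~\ref{thm:cs} provides the surface.
\end{proof}

For Theorem~\ref{thm:main} we need one topological input. For Montesinos knots it is an analogue, with tunnels, of Oertel's theorem~\cite{Oe} that three tangles leave no room for a closed essential surface.

\begin{pro}\label{pro:mont}
Every knot as in Theorem~\ref{thm:main} has a tunnel system whose meridians control the empty family in its exterior $H$.
\end{pro}

\begin{proof}
For knots of the second type this follows from Theorem~\ref{thm:cs}. So let $K$ be a Montesinos knot whose tangles have fractions $r_1,r_2,r_3\in\QQ$, with denominators $q_i\ge1$. Allowing integer values covers the case of fewer tangles and any additional twisting. The determinant $|q_1q_2q_3(r_1+r_2+r_3)|$ of $K$ is odd, so
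\[ r_1+r_2+r_3\ne0. \]

The tangles lie in balls $B_1,B_2,B_3$, indexed modulo $3$, and $B_i$ is joined to $B_{i+1}$ by two parallel strands. In each ball take the standard tunnel joining its two strings. The exterior $H$ of this system is isotopic to the exterior of the three balls and the six strands. That is the exterior of a planar graph, hence a handlebody. Let $x_i$ and $y_i$ be the Wirtinger generators of the outer and inner strands running from $B_i$ to $B_{i+1}$. Then
\[ x_1y_1=x_2y_2=x_3y_3=:h, \]
and $\pi_1(H)$ is generated by $x_1,x_2,x_3$ and $h$.

The four-holed sphere $Q_i=\partial B_i\cap\partial H$ has fundamental group generated by $x_{i-1}$, $x_i$ and $h$. Label the simple closed curves on $Q_i$ by slopes in the usual way, so that $h$ has slope $\infty$, the curve $x_{i-1}x_i^{-1}$ has slope $0$, and the meridian $c_i$ of the tunnel has slope $r_i$. Curves of slopes $a/b$ and $a'/b'$ have intersection number $2|ab'-a'b|$. Applying $k$ Dehn twists about $h$ to the curve of slope $0$ gives the simple closed curve
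\[ \gamma_{i,k}=x_{i-1}\,h^kx_i^{-1}h^{-k}. \]
It has slope $2\eta k$, where the sign $\eta$ does not depend on $i$, by the cyclic symmetry of the picture.

Let $\pi_1(H)$ act on a tree so that $\partial H\setminus(c_1\cup c_2\cup c_3)$ is elliptic. We must find a fixed vertex. The two pairs of pants in $Q_i\setminus c_i$ are elliptic. Write $\pi_1(Q_i)=G*_{\langle c_i\rangle}G'$, and let $d_i$ be the distance between $\Fix(G)$ and $\Fix(G')$. We claim that
\begin{equation}\label{eq:length}
\ell(\alpha)=d_i\cdot\iota(\alpha,c_i)\quad\text{for every simple closed curve }\alpha\subset Q_i,
\end{equation}
where $\iota$ is the geometric intersection number. This is clear if $d_i=0$ or if $\alpha$ misses $c_i$. Otherwise, $\alpha$ is conjugate to an alternating product of $\iota(\alpha,c_i)$ elements of $G$ and $G'$, one for each arc of $\alpha\setminus c_i$. An essential simple arc from $c_i$ to itself in a pair of pants encloses one of the other boundary curves. So each factor generates its group $G$ or $G'$ together with $c_i$. Now $c_i$ fixes the segment joining $\Fix(G)$ to $\Fix(G')$ pointwise, and hence no factor fixes the edge of this segment adjacent to the fixed tree of its group. The translates of the segment by the partial products therefore concatenate without backtracking, and \eqref{eq:length} follows.

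Suppose $\ell(h)=\sigma>0$. By \eqref{eq:length}, $d_i=\sigma/(2q_i)$ and
\[ \ell(\gamma_{i,k})=\sigma\,|2k-\eta r_i|. \]
Identify the axis of $h$ with the real line so that $h$ translates by $+\sigma$. The elements $x_i$ and $y_i$ are elliptic with product $h$, so by (T3) the tree $\Fix(x_i)$ meets the axis in a single point $\xi_i$. Then $\Fix(h^kx_ih^{-k})$ meets the axis only in $\xi_i+k\sigma$. For large $k$, (T3) gives
\[ \ell(\gamma_{i,k})=2(\xi_i+k\sigma-\xi_{i-1}). \]
Comparing the two expressions yields $\xi_i-\xi_{i-1}=-\eta r_i\sigma/2$. Summing over $i$ gives $r_1+r_2+r_3=0$, a contradiction.

So $h$ is elliptic. Then \eqref{eq:length} gives $d_i=0$, and each $Q_i$ is elliptic. The three subtrees $\Fix(x_i)\cap\Fix(h)$ therefore meet pairwise. By the Helly property of trees they have a common vertex, which is fixed by $\pi_1(H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
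We apply Theorem~\ref{thm:criterion} twice, with $C$ empty both times. First take $Y=H$, and let $D$ be the meridians given by Proposition~\ref{pro:mont}. Then $\Sk(H)$ is almost finitely generated over $\Sk(\partial H\setminus D)$. Hence its quotient $\Sk(E)$ is almost finitely generated over $\Sk(\partial E)$.

Next take $Y=E$, and let $D$ be a curve whose slope $\gamma$ is not a boundary slope. By Theorem~\ref{thm:cs}, $D$ controls the empty family. We conclude that
\begin{equation}\label{eq:fg}
\Sk(E)\text{ is almost finitely generated over }R[\gamma]\text{ unless }\gamma\text{ is a boundary slope.}
\end{equation}
By Proposition~\ref{pro:jones}, a rational number which is not a boundary slope is not a Jones slope.
\end{proof}

\begin{rem*}
Montesinos knots with four or more non-integral tangles contain essential Conway spheres, and the last step of Proposition~\ref{pro:mont} fails for them. For those knots we obtain only Theorem~\ref{thm:all}. Our argument also says nothing about the linear terms of $d_\pm(n)$, which are the subject of the Strong Slope Conjecture of~\cite{KT}.
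\end{rem*}

We finish with the application to closed manifolds, in a form slightly stronger than Corollary~\ref{cor:dks}.

\begin{cor}\label{cor:closed}
Let $M$ be a closed oriented 3--manifold satisfying one of the following.
\begin{enumerate}
\item $M$ is irreducible, contains no essential surface, and is obtained by Dehn surgery on a knot as in Theorem~\ref{thm:main}.
\item $M$ is obtained from a handlebody $H$ of positive genus by attaching 2--handles along a family $D$ of non-contractible curves and then 3--handles, and $H$ contains no essential surface bounded by parallel copies of curves of $D$.
\end{enumerate}
Then $\Sk(M)[1/k]$ is finitely generated over $R[1/k]$ for some integer $k\ge1$. If in addition the $\SL_2(\CC)$--character scheme of $M$ is reduced, then the dimension of $\Sk(M)\otimes\QQ(A)$ is the number of $\SL_2(\CC)$--characters of $\pi_1(M)$.
\end{cor}

\begin{proof}
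In case (1), write $M=E(\gamma)$. A closed essential surface in $E$ would give an action of $\pi_1(E)$ on a tree with $\partial E$ elliptic and no fixed vertex. Pulling it back to $\pi_1(H)$ would contradict Proposition~\ref{pro:mont}, since $\pi_1(\partial H)\to\pi_1(H)$ is onto. So $E$ has no closed essential surface. By \cite[Theorem 2.0.3]{CGLS}, filling such a knot exterior along a boundary slope gives a Haken manifold, a connected sum of two lens spaces, or $S^1\times S^2$. Hence $\gamma$ is not a boundary slope. The module $\Sk(M)$ is a quotient of $\Sk(E)$ on which $\gamma$ acts as $-A^2-A^{-2}$, so it is almost finitely generated over $R$ by \eqref{eq:fg}.

In case (2), $D$ controls the empty family by Theorem~\ref{thm:cs}. So $\Sk(H)$ is almost finitely generated over $\Sk(\partial H\setminus D)$ by Theorem~\ref{thm:criterion}. Links in a collar of $\partial H\setminus D$ can be pushed into the 3--handles, and therefore act on the quotient $\Sk(M)$ by scalars. Again $\Sk(M)$ is almost finitely generated over $R$.

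This proves the first assertion. In particular $\Sk(M)\otimes\QQ$ is finitely generated over $\QQ[A^{\pm1}]$, and under that hypothesis the dimension formula is \cite[Theorem 1.1]{DKS}.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AF} N. Abdiel and C. Frohman, \emph{The localized skein algebra is Frobenius}, Algebr. Geom. Topol. 17 (2017).

\bibitem{BD} G. Belletti and R. Detcherry, \emph{An effective proof of finiteness for Kauffman bracket skein modules}, arXiv:2507.02589.

\bibitem{BW} F. Bonahon and H. Wong, \emph{Representations of the Kauffman bracket skein algebra I: invariants and miraculous cancellations}, Invent. Math. 204 (2016).

\bibitem{CKT} A. Casella, C. Katerba and S. Tillmann, \emph{Ideal points of character varieties, algebraic non-integral representations, and undetected closed essential surfaces in 3--manifolds}, arXiv:1808.02535.

\bibitem{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, arXiv:0809.0415.

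\bibitem{C} E. Chesebro, \emph{Closed surfaces and character varieties}, Algebr. Geom. Topol. 13 (2013).

\bibitem{CGLS} M. Culler, C. McA. Gordon, J. Luecke and P. B. Shalen, \emph{Dehn surgery on knots}, Ann. of Math. 125 (1987).

\bibitem{CM} M. Culler and J. W. Morgan, \emph{Group actions on $\mathbb{R}$-trees}, Proc. London Math. Soc. 55 (1987).

\bibitem{CS} M. Culler and P. B. Shalen, \emph{Varieties of group representations and splittings of 3--manifolds}, Ann. of Math. 117 (1983).

\bibitem{DKS} R. Detcherry, E. Kalfagianni and A. S. Sikora, \emph{Kauffman bracket skein modules of small 3--manifolds}, arXiv:2305.16188.

\bibitem{DKS2} R. Detcherry, E. Kalfagianni and A. S. Sikora, \emph{Skein modules and character varieties of Seifert manifolds}, arXiv:2405.18557.

\bibitem{FG} C. Frohman and R. Gelca, \emph{Skein modules and the noncommutative torus}, Trans. Amer. Math. Soc. 352 (2000).

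\bibitem{FKL} C. Frohman, J. Kania-Bartoszynska and T. T. Q. L\^e, \emph{Unicity for representations of the Kauffman bracket skein algebra}, Invent. Math. 215 (2019).

\bibitem{FKP} D. Futer, E. Kalfagianni and J. S. Purcell, \emph{Slopes and colored Jones polynomials of adequate knots}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem{G1} S. Garoufalidis, \emph{The Jones slopes of a knot}, Quantum Topol. 2 (2011).

\bibitem{G2} S. Garoufalidis, \emph{The degree of a $q$-holonomic sequence is a quadratic quasi-polynomial}, Electron. J. Combin. 18 (2011).

\bibitem{GL} S. Garoufalidis and T. T. Q. L\^e, \emph{The colored Jones function is $q$-holonomic}, Geom. Topol. 9 (2005).

\bibitem{GLV} S. Garoufalidis, C. R. S. Lee and R. van der Veen, \emph{The slope conjecture for Montesinos knots}, Internat. J. Math. 31 (2020).

\bibitem{GV} S. Garoufalidis and R. van der Veen, \emph{Quadratic integer programming and the slope conjecture}, New York J. Math. 22 (2016).

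\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique II}, Publ. Math. IH\'ES 8 (1961).

\bibitem{GJS} S. Gunningham, D. Jordan and P. Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. 232 (2023).

\bibitem{HO} A. Hatcher and U. Oertel, \emph{Boundary slopes for Montesinos knots}, Topology 28 (1989).

\bibitem{Ka} E. Kalfagianni, \emph{Torsion in skein modules and shared knot surgeries}, arXiv:2608.12668.

\bibitem{KT} E. Kalfagianni and A. T. Tran, \emph{Knot cabling and the degree of the colored Jones polynomial}, New York J. Math. 21 (2015).

\bibitem{Le06} T. T. Q. L\^e, \emph{The colored Jones polynomial and the A-polynomial of knots}, Adv. Math. 207 (2006).

\bibitem{Le15} T. T. Q. L\^e, \emph{On Kauffman bracket skein modules at roots of unity}, Algebr. Geom. Topol. 15 (2015).

\bibitem{LV} C. R. S. Lee and R. van der Veen, \emph{Slopes for pretzel knots}, New York J. Math. 22 (2016).

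\bibitem{LYL} X. Leng, Z. Yang and X. Liu, \emph{The slope conjectures for 3-string Montesinos knots}, New York J. Math. 25 (2019).

\bibitem{Ma} J. March\'e, \emph{The Kauffman skein algebra of a surface at $\sqrt{-1}$}, Math. Ann. 351 (2011).

\bibitem{MT} K. Motegi and T. Takata, \emph{The slope conjecture for graph knots}, Math. Proc. Cambridge Philos. Soc. 162 (2017).

\bibitem{Oe} U. Oertel, \emph{Closed incompressible surfaces in complements of star links}, Pacific J. Math. 111 (1984).

\bibitem{Prz} J. H. Przytycki, \emph{Fundamentals of Kauffman bracket skein modules}, Kobe J. Math. 16 (1999).

\bibitem{PS00} J. H. Przytycki and A. S. Sikora, \emph{On skein algebras and $Sl_2(\mathbb{C})$-character varieties}, Topology 39 (2000).

\bibitem{PS19} J. H. Przytycki and A. S. Sikora, \emph{Skein algebras of surfaces}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

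\end{thebibliography}

\end{document}
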